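\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Sharp instability of asymptotically $H^1$-stable peakons]{\bf Sharp instability of asymptotically $H^1$-stable peakons in the Camassa--Holm equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Peakons of the Camassa--Holm equation are orbitally stable in $H^1$, yet Natali and Pelinovsky found small perturbations that grow in $W^{1,\infty}$. We classify all small perturbations in $H^1\cap W^{1,\infty}$. Depending on explicit conditions on the initial momentum, the largest distance from the solution to the orbit of the peakon is small, close to one, or infinite. We compute the nonlinear growth law and the asymptotics of the breaking time. We also prove that every conservative $H^1$ solution resolves into a train of peakons. As a consequence, peakons are asymptotically stable in $H^1$ without any sign condition, while the $W^{1,\infty}$ instability is present at arbitrarily late times unless the initial momentum vanishes on a right half-line.
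\end{abstract}

\maketitle

\section{Introduction}

We study the Camassa--Holm (CH) equation \cite{CH} in its nonlocal form
\begin{equation}\label{CH}
u_t+uu_x+\frac12\varphi'\ast\Big(u^2+\frac12u_x^2\Big)=0,\qquad \varphi(x):=e^{-|x|},\quad x\in\R .
\end{equation}
Its traveling waves $c\varphi(x-ct)$ are called {\em peakons}, and the distribution $m:=u-u_{xx}$ is called the {\em momentum}. Each $u_0\in H^1=H^1(\R)$ generates a unique global conservative solution \cite{BC,BCZ,HR}, and $u$ always denotes this solution. The functionals
\[
E(u)=\int_\R(u^2+u_x^2)\,dx=\|u\|_{H^1}^2,\qquad F(u)=\int_\R u(u^2+u_x^2)\,dx
\]
keep their initial values for almost every $t$. The equation is also locally solvable \cite{LPS} in
\[
\W:=H^1\cap W^{1,\infty},\qquad \|v\|_\W:=\|v\|_{H^1}+\|v'\|_{L^\infty}.
\]
For $u_0\in\W$, the {\em breaking time} $T\in(0,\infty]$ is the supremum of all $\tau$ such that $u_x$ is bounded on $(0,\tau)\times\R$. We write $\xi(t)$ for the characteristic defined by $\xi'=u(t,\xi)$, $\xi(0)=0$. For a perturbed peakon with a single peak, initially at the origin, $\xi(t)$ is the position of the peak \cite{NP}.

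Constantin and Strauss \cite{CS} proved that $\varphi$ is orbitally stable in $H^1$, and Gao, Liu, and Wong \cite{GLW} extended this beyond the breaking time. Molinet proved asymptotic stability when $m_0:=u_0-u_0''$ is a nonnegative finite measure \cite{Mol1}, and later when it is a finite measure whose negative part lies to the left of its positive part \cite{Mol2}. In the stronger norm of $\W$, Natali and Pelinovsky obtained the opposite conclusion.

\begin{theorem}\cite{NP}\label{th-NP}
For each $\delta>0$ one can find $u_0\in\W$, of class $C^1$ on both sides of the origin, and $t_0>0$ such that $\|u_0-\varphi\|_\W<\delta$ and $\|u_x(t_0,\cdot)-\varphi'(\cdot-\xi(t_0))\|_{L^\infty}>1$.
\end{theorem}

The perturbation in Theorem \ref{th-NP} is special: its slope immediately to the right of the peak is negative and much larger than its $H^1$ norm. Growing and breaking perturbations have since been constructed for peaked periodic waves \cite{MP} and for peakons of the Novikov equation \cite{CP}, and spectral instability was proved in \cite{LP}. A recent account of the subject is given in \cite{Pal}. These works leave open which perturbations grow, how far they grow, and what happens afterwards. We answer these three questions here.

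We call $m_0$ {\em ordered} if there is $x_0\in[-\infty,\infty]$ such that $m_0\le0$ on $(-\infty,x_0)$ and $m_0\ge0$ on $(x_0,\infty)$ as distributions. We also set
\[
\rho(u_0):=\|e^{-x}(u_0+u_0')\|_{L^\infty(0,\infty)},\qquad
D(u_0):=\sup_{0\le t<T}\ \inf_{\zeta\in\R}\|u(t,\cdot)-\varphi(\cdot-\zeta)\|_\W .
\]
Note that $\rho(u_0)=0$ exactly when $u_0(x)=u_0(0)e^{-x}$ for $x>0$, that is, when there is no momentum ahead of the peak. Our main result is the following classification.

\begin{theorem}\label{th-main}
There are $\delta_0,C>0$ such that every $u_0\in\W$ with $\delta:=\|u_0-\varphi\|_\W\le\delta_0$ falls into one of three cases.
\begin{itemize}
\item[(i)] If $m_0$ is ordered and $\rho(u_0)=0$, then $T=\infty$ and $\|u(t,\cdot)-\varphi(\cdot-\xi(t))\|_\W\le C\delta$ for all $t\ge0$. In particular, $D(u_0)\le C\delta$.
\item[(ii)] If $m_0$ is ordered and $\rho(u_0)>0$, then $T=\infty$ and $1-C\delta\le D(u_0)\le1+C\sqrt\delta$.
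\item[(iii)] If $m_0$ is not ordered, then $T<\infty$ and $D(u_0)=\infty$.
\end{itemize}
Moreover, for every $\theta\in(0,2)$ there are $\delta_\theta,C_\theta>0$ such that, whenever $\delta\le\delta_\theta$ and $\rho(u_0)>0$, some $t_0\in(0,T)$ satisfies
\begin{equation}\label{escape}
\|u_x(t_0,\cdot)-\varphi'(\cdot-\xi(t_0))\|_{L^\infty}>\theta,\qquad
t_0\le(1+C_\theta\sqrt\delta)\log\frac1{\rho(u_0)}+C_\theta .
\end{equation}
\end{theorem}

Thus the conclusion of Theorem \ref{th-NP} holds for every small perturbation except those in case (i), which lie in a subspace of infinite codimension. The data $\varphi+\eps\varphi(\cdot+1)$, $\varphi+\eps\varphi(\cdot-1)$, and $\varphi-\eps\varphi(\cdot-1)$ realize the three cases. By the symmetry $u(t,x)\mapsto u(-t,-x)$, the multiples of $\varphi$ are the only data near $\varphi$ whose solutions stay close to its orbit in $\W$ in both time directions. The range $\theta<2$ is optimal, because $m_0\ge0$ and $E(u_0)<2$ imply $|u_x|\le u<1$ at all times. The next theorem gives the growth law in each fixed direction, and shows that the leading term of the time bound in (\ref{escape}) is optimal too.

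\begin{theorem}\label{th-law}
Let $u_0=\varphi+\eps v_0$ with a fixed $v_0\in\W$. Set $\alpha(x):=e^{-x}(v_0+v_0')(x)$ and $\rho_\pm:=\|\max(\pm\alpha,0)\|_{L^\infty(0,\infty)}$, and fix $\sigma_0>0$ with $\sigma_0\rho_-<2$. For small $\eps>0$, uniformly over $t\ge0$ with $\sigma:=\eps e^t\le\sigma_0$, we have $t<T$ and
\begin{equation}\label{law}
\|u_x(t,\cdot)-\varphi'(\cdot-\xi(t))\|_{L^\infty}
=\max\Big\{\frac{2\rho_+\sigma}{2+\rho_+\sigma},\ \frac{2\rho_-\sigma}{2-\rho_-\sigma}\Big\}+O(\sqrt\eps).
\end{equation}
If $\rho_->0$, then $T=\log\dfrac{2}{\eps\rho_-}+O(\sqrt\eps)$.
\end{theorem}

Case (iii) of Theorem \ref{th-main} rests on a breaking criterion that requires no smallness.

\begin{theorem}\label{th-break}
For every $u_0\in\W$, we have $T=\infty$ if and only if $m_0$ is ordered. In this case $m(t,\cdot)$ is ordered for all $t\ge0$.
\end{theorem}

For smooth data this criterion is due to McKean \cite{McK1,McK2}; see also Constantin \cite{C} for the sufficiency. Luo, Ye, and Yin \cite{LYY} recently proved it for all $u_0\in H^s$ with $s>5/2$. These results concern a continuous momentum, so they apply to no function that is close to $\varphi$ in $\W$. In Theorem \ref{th-break}, $m_0$ is not even assumed to be a measure.

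To describe the later evolution, we use the spectral problem of \cite{CH},
\begin{equation}\label{spec}
-f''+\frac14f=\frac1{2c}\,m_0f,\qquad f\in H^1 .
\end{equation}
Let $c_1,c_2,\dots$ be the finite or infinite sequence of numbers $c\neq0$ for which (\ref{spec}) has a nonzero solution.

\begin{theorem}\label{th-res}
For every $u_0\in H^1$ we have $2\sum_jc_j^2=E(u_0)$, and there are functions $x_j(t)$ with $x_j(t)/t\to c_j$ as $t\to\infty$ such that, for every $n$,
\begin{equation}\label{res}
\lim_{t\to\infty}\Big\|u(t,\cdot)-\sum_{j\le n}c_j\varphi(\cdot-x_j(t))\Big\|_{H^1}^2=2\sum_{j>n}c_j^2 .
\end{equation}
\end{theorem}

The splitting into peakons was anticipated by McKean \cite{McK3}. It was established by inverse spectral methods for multipeakons \cite{BSS,EK}, for a class of infinite sums of peakons \cite{Li}, for solutions whose momentum remains a finite measure \cite{ET}, and for conservative solutions with strong spatial decay \cite{Eck}. Theorem \ref{th-res} covers the whole energy space and gives convergence in the energy norm. Its proof does not solve an inverse problem. It leads to a version of the instability theorem in which neither smallness nor Lipschitz regularity is assumed.

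\begin{theorem}\label{th-late}
Let $u_0\in H^1$ be positive at some point. Then $c:=\max_jc_j$ is positive. Let $x_c(t)$ be the corresponding function in Theorem \ref{th-res}, and let $\beta\in(0,c)$ exceed all other $c_j$. Then
\begin{equation}\label{asymp}
\lim_{t\to\infty}\|u(t,\cdot)-c\varphi(\cdot-x_c(t))\|_{H^1(\beta t,\infty)}=0 .
\end{equation}
If $\|u_0-\varphi\|_{H^1}\le\delta$ with $0<\delta\le\frac12$, then $|c-1|\le\delta$ and one can take $\beta=\delta$. On the other hand, if the support of $m_0$ is not bounded from above, then
\begin{equation}\label{late}
\limsup_{t\to\infty}\ \inf_{\zeta\in\R}\|u(t,\cdot)-c\varphi(\cdot-\zeta)\|_{W^{1,\infty}(\beta t,\infty)}\ge c,
\end{equation}
where $\|v\|_{W^{1,\infty}}:=\|v\|_{L^\infty}+\|v'\|_{L^\infty}\in[0,\infty]$.
\end{theorem}

The limit (\ref{asymp}) is the asymptotic stability of the peakon, without the hypotheses on the momentum made in \cite{Mol1,Mol2}.

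Section 2 collects the equations along characteristics. Theorem \ref{th-break} is proved in Section 3, Theorems \ref{th-main} and \ref{th-law} in Section 4, and Theorems \ref{th-res} and \ref{th-late} in Section 5. Section 6 lists some remaining questions.

\section{Evolution along characteristics}

Characteristics are labeled by their initial position $s$. A dot denotes the time derivative at fixed $s$, and $E_0:=E(u_0)$. We use the construction of Bressan and Constantin in the following form.

\begin{lemma}\cite[Theorems 1 and 2]{BC}\label{lem-BC}
For $u_0\in H^1$ there are functions $X,V,w,p$ of $(t,s)$, equal to $s,u_0(s),1,u_0'(s)$ at $t=0$, such that $V=u(t,X)$ and
\begin{gather}
\dot X=V,\qquad \dot V=P_--P_+,\qquad \dot w=\tfrac12p,\qquad \dot p=(V^2-P_+-P_-)w,\label{lag}\\
X_s=w^2,\qquad V_s=wp,\qquad \int_\R(V^2w^2+p^2)\,ds=E_0,\label{lag2}
\end{gather}
where
\[
P_\pm(t,s):=\frac12\int_{\pm(s'-s)>0}e^{-|X(t,s)-X(t,s')|}\Big(V^2w^2+\frac12p^2\Big)(t,s')\,ds' .
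\]
The functions $X,V,P_\pm$ are continuous, and locally absolutely continuous in $s$, while $w,p$ are defined for a.e.\ $s$. Moreover, $E(u(t,\cdot))\le E_0$ for all $t$, and convergence of the data in $H^1$ implies locally uniform convergence of the solutions.
\end{lemma}

In terms of the variables $(v,q)$ of \cite{BC}, we have $(w,p)=\sqrt{q(1+u_0'^2)}\,(\cos\frac v2,\sin\frac v2)$. Since $V^2\le E_0/2$ and $0\le P_++P_-\le E_0/2$, the linear system for $(w,p)$ gives
\begin{equation}\label{wp}
e^{-Ct}(1+u_0'(s)^2)\le w^2+p^2\le e^{Ct}(1+u_0'(s)^2).
\end{equation}
Hence the zeros of $w(\cdot,s)$ are isolated. By Fubini's theorem, almost every $t$ is {\em regular}, meaning that $w(t,s)\ne0$ for a.e.\ $s$. At a regular time, $X(t,\cdot)$ has a locally absolutely continuous inverse, $u_x(t,X)=p/w$, and no energy is concentrated. At such times $E(u)=E_0$, and also $F(u)=F(u_0)$ \cite{GLW}.

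If $u_0\in\W$, then $\essinf_sw(t,s)$ is continuous in $t$, and $p/w$ is bounded as long as it is positive. By (\ref{wp}), $\|p/w\|_{L^\infty}\to\infty$ as $t$ approaches the first zero of $\essinf_sw$. This zero is therefore $T$. Since the time derivative of $p/w$ is at most $V^2$,
\begin{equation}\label{blow}
T<\infty\quad\Longrightarrow\quad \essinf_xu_x(t,x)\to-\infty\ \text{ as }t\nearrow T .
\end{equation}
By continuity in $t$, essential bounds in $s$ hold for all $t<T$ at once outside a single null set of labels.

We now define
\[
\psi_\pm:=Vw\pm p,\qquad J_\pm:=\int_{\pm(s'-s)>0}\psi_\pm^2\,ds',\qquad
I_\pm:=\int_{\pm(s'-s)>0}e^{-|X(t,s)-X(t,s')|}\psi_\pm^2\,ds',
\]
so that $0\le I_\pm\le J_\pm$. We also set
\[
A:=u+u_x,\qquad B:=u-u_x,
\]
and keep the same letters for the values $A=\psi_+/w$ and $B=\psi_-/w$ along characteristics. For strong solutions, the equations for $A$ and $B$ below go back to McKean \cite{McK1} (see also \cite{Br}), and the equation for $J_+$ appears in \cite{LYY}.

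\begin{lemma}\label{lem-id}
For every $u_0\in H^1$ and $t\ge0$,
\begin{gather}
E_0=2V^2+J_++J_-,\qquad \dot V=\tfrac14(I_--I_+),\qquad \dot J_\pm=\pm VI_\pm,\label{J}\\
\dot w=\pm\tfrac12(\psi_\pm-Vw),\qquad \dot\psi_\pm=\pm\tfrac12(V\psi_\pm-I_\pm w).\label{psi}
\end{gather}
Wherever $w\ne0$,
\begin{equation}\label{AB}
\dot A=VA-\tfrac12A^2-\tfrac12I_+,\qquad \dot B=-VB+\tfrac12B^2+\tfrac12I_- .
\end{equation}
Finally, if $\pm(s-s_0)>0$, then
\begin{equation}\label{profile}
\big|V(t,s)-V(t,s_0)\varphi(X(t,s)-X(t,s_0))\big|\le\sqrt{J_\pm(t,s_0)} .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{lag2}), $\psi_\pm^2=V^2w^2+p^2\pm(V^2)_s$. Integrating this identity gives the first formula in (\ref{J}). Integrating it by parts against the exponential weight gives $4P_\pm=V^2+I_\pm$. With this relation, (\ref{lag}) yields the formula for $\dot V$ and (\ref{psi}), and hence (\ref{AB}). Next,
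\begin{equation}\label{sder}
V_s=\pm(w\psi_\pm-Vw^2),\qquad \partial_sI_\pm=\pm(w^2I_\pm-\psi_\pm^2).
\end{equation}
Together with (\ref{psi}), this gives
\begin{equation}\label{local}
\partial_t(\psi_\pm^2)=-\partial_s(VI_\pm),
\end{equation}
and integration in $s$ gives $\dot J_\pm=\pm VI_\pm$. To get (\ref{profile}), integrate $(Ve^{\pm X})_s=\pm e^{\pm X}w\psi_\pm$ from $s_0$ to $s$ and apply the Cauchy--Schwarz inequality with $w^2ds=dX$.
\end{proof}

The reflection $u(t,x)\mapsto-u(t,-x)$ preserves the class of conservative solutions and replaces $A(t,x)$ by $-B(t,-x)$.

\section{Breaking of Lipschitz solutions}

We have $(e^{-x}A)_x=-e^{-x}m$ and $(e^xB)_x=e^xm$. Therefore, if a function in $\W$ has ordered momentum with dividing point $x_0$, then
\begin{equation}\label{order}
\begin{array}{l}
e^{-x}A\text{ is nonnegative and nonincreasing on }(x_0,\infty),\\
e^xB\text{ is nondecreasing on }(x_0,\infty),\qquad B\le0\text{ on }(-\infty,x_0).
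\end{array}
\end{equation}
In particular, $u_x\ge-|u|$. A distributional limit of ordered momenta is ordered, as one sees by passing to a subsequence along which the dividing points converge in $[-\infty,\infty]$.

\begin{lemma}\label{lem-suff}
If $u_0\in\W$ and $m_0$ is ordered, then $T=\infty$ and $m(t,\cdot)$ is ordered for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $\gamma_n(x)=\sqrt{n/2\pi}\,e^{-nx^2/2}$. We claim that $m_0\ast\gamma_n$ is ordered. This is clear if $x_0=\pm\infty$. Otherwise we translate so that $x_0=0$. For a test function $\phi\ge0$, the function $x\phi$ is an $H^1$ limit of functions of the same form that vanish near $0$. Since $m_0\in H^{-1}$, it follows that $xm_0\ge0$ on $\R$. Hence
\[
\frac{d}{dx}\Big[e^{nx^2/2}(m_0\ast\gamma_n)(x)\Big]=n\big\langle y\,m_0(y),\,e^{nxy}\gamma_n(y)\big\rangle\ge0,
\]
which proves the claim.

Data in $H^3$ with ordered momentum generate global strong solutions \cite[Theorems 4.1 and 4.4]{C}. Their momentum stays ordered because $m(t,X)X_s^2=m_0$. The solutions $u^n$ with data $u_0\ast\gamma_n$ therefore satisfy $u^n_x\ge-|u^n|\ge-\sqrt{E_0/2}$. By Lemma \ref{lem-BC}, this bound and the ordering pass to $u$. Then (\ref{blow}) gives $T=\infty$.
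\end{proof}

For the converse we use $z:=e^X$, $a:=A/z$, and $b:=Bz$. For $t<T$, equations (\ref{AB}) become
\begin{equation}\label{ab}
\dot a=-\frac12za^2-\frac12H,\qquad \dot b\ge\frac{b^2}{2z},\qquad
H:=\frac{I_+}{z}=\int_s^\infty a^2z_s\,ds' .
\end{equation}

\begin{lemma}\label{lem-split}
If $u_0\in\W$ and $T=\infty$, there is $s_*\in[-\infty,\infty]$ such that $a(\cdot,s)\ge0$ on $[0,\infty)$ for a.e.\ $s>s_*$, and $b(\cdot,s)\le0$ on $[0,\infty)$ for a.e.\ $s<s_*$.
\end{lemma}

\begin{proof}
We consider only labels for which $w(\cdot,s)>0$ on $[0,\infty)$, so that $a$ and $b$ stay finite. Let $S_-$ be the set of labels for which $a<0$ at some time, and $S_+$ the set for which $b>0$ at some time. Integrating the resulting inequalities for $1/a$ and $1/b$ in (\ref{ab}) shows that $\int_0^\infty z\,dt<\infty$ on $S_-$ and $\int_0^\infty z^{-1}dt<\infty$ on $S_+$. If $s_1\le s_2$, then $z(t,s_1)^{-1}+z(t,s_2)\ge2$, so we cannot have both $s_1\in S_+$ and $s_2\in S_-$. Thus $s_*:=\sup S_-$ has the required property.
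\end{proof}

The next lemma represents $a(0,\cdot)$ as a limit of monotone functions, so that $a$ never has to be differentiated in $s$. Its last step is the divergence of $\int dt/X_s$. This mechanism was used for smooth solutions of the CH equation with linear dispersion by Liu, Luo, and Yin \cite{LLY}.

\begin{lemma}\label{lem-nec}
Under the assumptions of Lemma \ref{lem-split}, $m_0\ge0$ on $(s_*,\infty)$.
\end{lemma}

\begin{proof}
Fix $\tau>0$. For $s>s_*$, solve backward in time
\[
\dot r=-\tfrac12zr^2-\tfrac12H,\qquad r(\tau,s)=0 .
\]
For a.e.\ $s$, comparison with the solution $a\ge0$ of the same equation shows that $r$ exists on $[0,\tau]$ and that $0\le r\le a$. Uniformly for $t\in[0,\tau]$, the function $a$ is locally bounded in $s$, and $z,H$ are locally Lipschitz in $s$. By continuous dependence, $r$ exists on $[0,\tau]$ for all $s>s_*$ and is locally Lipschitz in $s$. Since $H_s=-a^2z_s$,
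\[
\dot r_s=-zr\,r_s+\tfrac12z_s(a^2-r^2),\qquad r_s(\tau,s)=0 .
\]
The source term is nonnegative, so $r_s\le0$ for $t\le\tau$. Thus $r(0,\cdot)$ is nonincreasing.

We have $z_s=zw^2$ and $\dot z_s=Az_s$. Hence $\nu:=(a-r)z_s\ge0$ solves $\dot\nu=\nu^2/(2w^2)$. As $\nu$ is finite on $[0,\tau]$,
\begin{equation}\label{gap}
0\le a(0,s)-r(0,s)\le2e^{-s}\Big(\int_0^\tau\frac{dt}{w(t,s)^2}\Big)^{-1}.
\end{equation}
For $s_1<s_2$ we have $\int_{s_1}^{s_2}w^2ds=X(t,s_2)-X(t,s_1)\le s_2-s_1+Ct$. By Fatou's lemma, $\liminf_{\tau\to\infty}\tau^{-2}\int_\tau^{2\tau}w^2dt<\infty$ for a.e.\ $s$. Since
\[
\tau^2\le\int_\tau^{2\tau}w^2dt\int_\tau^{2\tau}w^{-2}dt,
\]
we get $\int_0^\infty w^{-2}dt=\infty$ for these $s$. Letting $\tau\to\infty$ in (\ref{gap}), we see that $a(0,s)=e^{-s}(u_0+u_0')(s)$ is an a.e.\ limit of nonincreasing functions on $(s_*,\infty)$. Its derivative $-e^{-s}m_0$ is therefore nonpositive there.
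\end{proof}

\begin{proof}[Proof of Theorem \ref{th-break}]
If $T=\infty$, then Lemma \ref{lem-nec} gives $m_0\ge0$ on $(s_*,\infty)$. The same argument for the reflected solution gives $m_0\le0$ on $(-\infty,s_*)$. The remaining assertions are Lemma \ref{lem-suff}.
\end{proof}

\section{Lipschitz perturbations of a single peakon}

In this section $\delta=\|u_0-\varphi\|_\W>0$ is small. We have $\xi(t)=X(t,0)$, and we write
\[
U(t):=V(t,0),\qquad j_\pm(t):=J_\pm(t,0).
\]
Let $t<T$, $\zeta\in\R$, and $v:=u-u(t,\zeta)\varphi(\cdot-\zeta)$. Since $\langle u,\varphi(\cdot-\zeta)\rangle_{H^1}=2u(t,\zeta)$, we have
\begin{equation}\label{dist}
\begin{gathered}
\|v\|_{H^1}^2=E_0-2u(t,\zeta)^2=\int_{-\infty}^\zeta B^2dx+\int_\zeta^\infty A^2dx,\\
v_x=A-v\ \text{ for }x>\zeta,\qquad v_x=v-B\ \text{ for }x<\zeta .
\end{gathered}
\end{equation}
The function $u_0(0)\varphi$ is the orthogonal projection of $u_0$ onto $\R\varphi$, so $j_+(0)+j_-(0)\le\delta^2$. At $t=0$ we also have $|U-1|\le\delta$, $|A|\le\delta$ for $s>0$, $|B|\le\delta$ for $s<0$, and $B\ge-\delta$ everywhere.

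The first lemma is the argument of Constantin and Strauss \cite{CS}, with the dependence on $\delta$ that we need.

\begin{lemma}\label{lem-max}
For $t<T$, the maximum $M(t)$ of $u(t,\cdot)$ satisfies $|M-1|\le C\delta$ and $E_0-2M^2\le C\delta$. Moreover, $u\ge-C\sqrt\delta$.
\end{lemma}

\begin{proof}
Expanding the squares shows that, for every $\zeta$,
\[
F(u)=\frac43u(t,\zeta)^3+\int_{-\infty}^\zeta uB^2dx+\int_\zeta^\infty uA^2dx .
\]
Let $U_0=u_0(0)$. Taking $t=0$ and $\zeta=0$ gives $F\ge\frac43U_0^3-C\delta^2>0$, so $M>0$. Taking for $\zeta$ a point of maximum at time $t$ gives $F\le ME_0-\frac23M^3$. Since $E_0\le2U_0^2+\delta^2$, we obtain $(M-U_0)^2(M+2U_0)\le C\delta^2$. This proves the first two bounds, and the last follows from (\ref{dist}).
\end{proof}

Fix $\theta\in(0,2)$ and put $\gamma:=1-\theta/2$. The function $N(t):=\|A(t,\cdot)\|_{L^\infty(\xi(t),\infty)}$ is continuous on $[0,T)$. Define
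\[
t_\theta:=\sup\{t<T:\ N\le\theta\text{ on }[0,t]\}.
\]
In the next two lemmas, the constants and the required smallness of $\delta$ depend on $\theta$.

\begin{lemma}\label{lem-peak}
If $t\le t_\theta$ and $t<T$, then $|U-1|\le C\delta$ and $j_\pm\le C\delta$. Moreover, every point of maximum $\zeta$ of $u(t,\cdot)$ satisfies $\zeta\le\xi+C\delta$.
\end{lemma}

\begin{proof}
By continuity of $U$, it suffices to prove this under the assumption that $U>0$ on $[0,t]$. Then $j_-\le\delta^2$ by (\ref{J}). If $\zeta\le\xi$, then (\ref{profile}) gives $U\le M\le U+\delta$.

Suppose that $\zeta>\xi$, and let $\ell:=\min(\zeta-\xi,\gamma/16)$. On $(\xi,\infty)$ we have $|u_x|\le|A|+|u|\le4$. On $(\zeta-\ell,\zeta)$ we therefore have $u\ge M-\gamma/4\ge1-\gamma/2$, and so $B=2u-A\ge\gamma$. By (\ref{dist}) and Lemma \ref{lem-max}, $\gamma^2\ell\le C\delta$. For small $\delta$ this forces $\ell=\zeta-\xi\le C\delta$, and hence $M-C\delta\le U\le M$.

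In both cases $|U-1|\le C\delta$, and $j_++j_-=E_0-2U^2\le C\delta$.
\end{proof}

\begin{lemma}\label{lem-time}
If $\rho:=\rho(u_0)>0$, then $t_\theta\le(1+C\sqrt\delta)\log(1/\rho)+C$.
\end{lemma}

\begin{proof}
For $t<t_\theta$, let $R(t)$ and $N_+(t)$ be the essential suprema over $s>0$ of $|a|$ and of $\max(A,0)$. The function $\Gamma:=e^\xi R$ is locally Lipschitz, with $\Gamma(0)=\rho$ and $\Gamma\le N\le2$.

On $(\xi,\infty)$ we have $|A|\le Re^x$. Splitting the integral at an arbitrary point $\ell\in\R$, we find for $s>0$ that
\[
H\le\int_\xi^\infty e^{-x}A^2dx\le R^2e^\ell+j_+e^{-\ell}.
\]
Minimizing over $\ell$ gives $H\le2R\sqrt{j_+}$. Then (\ref{ab}) yields $\partial_t|a|\ge-(\frac12N_++\sqrt{j_+})R$. We integrate this over an arbitrary time interval, take the supremum over $s>0$, and use Lemma \ref{lem-peak}. The result is that, for a.e.\ $t<t_\theta$,
\begin{equation}\label{Gamma}
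\dot\Gamma\ge\Big(1-C\sqrt\delta-\frac12N_+\Big)\Gamma\ge\frac\gamma2\Gamma .
\end{equation}
In particular, $\int_0^t\Gamma\,dt'\le2\Gamma(t)/\gamma\le4/\gamma$.

Where $s>0$ and $A>0$, the bound (\ref{profile}) gives $VA\le2\Gamma+\sqrt{j_+}A$. By (\ref{AB}), $\dot A\le2\Gamma$ whenever $A\ge2\sqrt{j_+}$. Therefore
\[
N_+(t)\le C\sqrt\delta+2\int_0^t\Gamma\,dt'\le C\sqrt\delta+\frac4\gamma\Gamma(t).
\]
Inserting this in the first inequality of (\ref{Gamma}) and integrating, we obtain $\log(2/\rho)\ge(1-C\sqrt\delta)t-8/\gamma^2$ for all $t<t_\theta$.
\end{proof}

\begin{lemma}\label{lem-stable}
If $T=\infty$ and $\rho(u_0)=0$, then $\|u(t,\cdot)-\varphi(\cdot-\xi(t))\|_\W\le C\delta$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Since $j_+(0)=0$ and $|\partial_tj_+|\le Cj_+$, we have $j_+\equiv0$, so $A=0$ for $s>0$. By (\ref{J}), $U$ is nondecreasing, and hence $1-\delta\le U\le\sqrt{E_0/2}\le1+\delta$ and $j_-\le\delta^2$. In view of (\ref{dist}), it remains to bound $B$ for $s<0$. For these labels,
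\[
|V-Ue^{X-\xi}|\le\delta,\qquad 0\le I_-\le\delta^2 .
\]
Since $V\ge-\delta$, equation (\ref{AB}) gives $\dot B\ge0$ whenever $B\le-2\delta$. Thus $B\ge-2\delta$.

If $V\ge2\delta$ and $B=2\delta$, then $\dot B<0$. So $B\le2\delta$ up to the first time $t_1\in[0,\infty]$ at which $V\le2\delta$. Suppose that $t_1$ is finite. Then $e^{X-\xi}\le4\delta$ at $t_1$. This inequality implies $V\le6\delta<U$, so $X-\xi$ decreases and the inequality persists. For $t\ge t_1$ we thus have $\dot B\ge\frac12B(B-12\delta)$ whenever $B>0$. If $B$ ever exceeded $12\delta$, it would blow up in finite time, contrary to $T=\infty$. Hence $|B|\le12\delta$.
\end{proof}

\begin{lemma}\label{lem-sat}
If $m_0$ is ordered and $\rho(u_0)>0$, then $1-C\delta\le D(u_0)\le1+C\sqrt\delta$.
\end{lemma}

\begin{proof}
By Theorem \ref{th-break}, $T=\infty$ and (\ref{order}) holds at every time. Fix $t$ and a point of maximum $\zeta$. On $(-\infty,x_0)$ we have $u_x\ge u$, so $\zeta\ge x_0$.

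For a.e.\ $x>\zeta$, (\ref{order}) gives $0\le e^{y-x}A(x)\le A(y)$ for $y\in(\zeta,x)$. Also $A(\zeta+)\le M$, because $\zeta$ is a point of maximum. Therefore
\[
A(x)^2=e^{2(\zeta-x)}A(x)^2+2\int_\zeta^xe^{2(y-x)}A(x)^2dy\le M^2+2(E_0-2M^2)\le1+C\delta .
\]
For a.e.\ $x<\zeta$ with $B(x)>0$ we have $x>x_0$, and the same computation gives $B(x)^2\le1+C\delta$. Since $V\ge-C\sqrt\delta$, equation (\ref{AB}) gives $\dot B\ge0$ whenever $B\le-2C\sqrt\delta$. Thus $B\ge-2C\sqrt\delta$ at all times. The upper bound on $D(u_0)$ now follows from (\ref{dist}) and Lemma \ref{lem-max}.

For the lower bound, take $\theta=1$ and $t=t_\theta$, which is finite by Lemma \ref{lem-time}. Then $N(t)=1$. Since $A\ge u-|u|\ge-C\sqrt\delta$, the points $x>\xi$ with $1-\delta\le A(x)\le1$ form a set of positive measure. Let $x$ be such a point, and let $\bar x:=\max(\xi,\zeta)$, so that $\bar x\le\xi+C\delta$. If $x>\bar x$, monotonicity gives
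\[
A(x)^2\big(1-e^{2(\bar x-x)}\big)\le2j_+\le C\delta .
\]
In every case, then, $x\le\xi+C\delta$. Consequently $u(t,x)=1+O(\delta)$ and $u_x(t,x)=O(\delta)$. Since $|\varphi'|=\varphi$ a.e., for every $\zeta'\in\R$ the function $v=u-\varphi(\cdot-\zeta')$ satisfies $|v|+|v_x|\ge u-|u_x|$ a.e. Hence $\|v\|_\W\ge1-C\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
Cases (i)--(iii) follow from Theorem \ref{th-break}, Lemmas \ref{lem-stable} and \ref{lem-sat}, and (\ref{blow}). To prove (\ref{escape}), apply Lemmas \ref{lem-peak} and \ref{lem-time} with $\theta':=1+\theta/2\in(\theta,2)$. If $t_{\theta'}=T$, then (\ref{blow}) provides a suitable $t_0$ slightly smaller than $T$. Otherwise take $t_0=t_{\theta'}$. Then $N(t_0)=\theta'$, and by (\ref{dist}) the norm in (\ref{escape}) is at least $\theta'-C\sqrt\delta>\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-law}]
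We first let $\sigma_0>0$ be arbitrary and work on the time interval where $\eps e^t\le\sigma_0$. The identities (\ref{J}), (\ref{psi}), and (\ref{profile}) hold there whether or not the solution has broken. Constants depend on $v_0$ and $\sigma_0$.

Since $|U|\le\sqrt{E_0/2}\le1+C\eps$, (\ref{J}) gives $j_\pm\le C\eps^2e^t\le C\eps$. It follows that $U=1+O(\eps)$, and hence $j_-\le C\eps^2$ and $\xi=t+O(\eps t)$.

For $s<0$ we have $V\ge-C\eps$ and $I_-\le C\eps^2$, so $\partial_t|B|\le C\eps|B|+\frac12B^2+C\eps^2$. The time interval has length $o(1/\eps)$. Therefore $|B|\le C\eps$ throughout, and $w=\exp\big(\frac12\int_0^t(V-B)dt'\big)$ has a positive lower bound independent of $s<0$.

For $s>0$, (\ref{profile}) gives $\dot z=Ue^\xi+O(\sqrt{j_+})z$, where $\int_0^t\sqrt{j_+}\,dt'\le C\sqrt\eps$. Thus
\begin{equation}\label{z}
z=(1+O(\sqrt\eps))(e^s+e^t-1).
\end{equation}
Set $(\hat w,\hat\psi):=e^{(X-s)/2}(w,\psi_+)$. By (\ref{psi}), $\partial_t\hat w=\frac12\hat\psi$ and $\partial_t\hat\psi=V\hat\psi-\frac12I_+\hat w$, with initial values $1$ and $\eps\alpha(s)e^s$. Hence
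\[
\hat\psi(t)=\eps\alpha z(t)-\frac12\int_0^t\frac{z(t)}{z(t')}I_+(t')\hat w(t')\,dt' .
\]
Here $z(t)/z(t')\le Ce^{t-t'}$ by (\ref{z}), $I_+(t')\le C\eps^2e^{t'}$, and $|\alpha|e^s\le C$. Denoting by $\|\hat w\|$ the supremum of $|\hat w(\cdot,s)|$ over the time interval, we obtain
\[
|\hat\psi-\alpha\sigma|\le C\eps+C\eps^{3/2}e^t(1+\|\hat w\|),\qquad
|\hat w-1-\tfrac12\alpha\sigma|\le C\sqrt\eps\,(1+\|\hat w\|).
\]
For small $\eps$, the second inequality implies $\|\hat w\|\le C$. Uniformly in $t$ and in a.e.\ $s>0$, we therefore have
\[
\hat w=1+\tfrac12\alpha\sigma+O(\sqrt\eps),\qquad \hat\psi=\alpha\sigma+O(\sqrt\eps).
\]
Since $\alpha$ decays at infinity, $\essinf_{s>0}\hat w=1-\frac12\rho_-\sigma+O(\sqrt\eps)$. Within our time interval, breaking occurs exactly at the first zero of this quantity. If $\rho_->0$, choosing $\sigma_0>2/\rho_-$ gives the formula for $T$. If $\sigma_0\rho_-<2$, there is no zero, and
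\[
A=\frac{\hat\psi}{\hat w}=\frac{2\alpha\sigma}{2+\alpha\sigma}+O(\sqrt\eps),\qquad s>0 .
\]
Together with (\ref{dist}) and the bound on $B$, this proves (\ref{law}).
\end{proof}

\section{Long-time evolution in the energy space}

Besides the usual scalar product $\langle\cdot,\cdot\rangle$ of $H^1$, we use the equivalent product
\[
(f,\phi):=\int_\R\Big(f'\phi'+\frac14f\phi\Big)dx=\int_\R\Big(f'+\frac f2\Big)\Big(\phi'+\frac\phi2\Big)dx .
\]
For $u\in H^1$, the formula $(K_uf,\phi):=\frac12\langle u,f\phi\rangle$ defines an operator on $H^1$ that is self-adjoint for this product, with $\|K_u\|\le C\|u\|_{H^1}$. Problem (\ref{spec}) reads $K_{u_0}f=cf$. We call $f$ {\em normalized} if $(f,f)=1$. The trace formula and the first-order system in the next lemma are versions of those in \cite{EK,Eck}.

\begin{lemma}\label{lem-spec}
Let $u\in H^1$. Then $K_u$ is a Hilbert--Schmidt operator, $\|K_u\|_{HS}^2=\frac12E(u)$, and the top of its spectrum is at least $\sup u$. Its nonzero eigenvalues are simple. For $c\ne0$ and $\lambda:=1/(2c)$, a function $f\in H^1$ satisfies $K_uf=cf$ if and only if, for some locally absolutely continuous $g$,
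\begin{equation}\label{sys}
f'=-\tfrac12f+h,\qquad g'=\tfrac12g-\lambda Ah,\qquad h:=g+\lambda Af .
\end{equation}
In this case $g\in L^2$ and $g(\pm\infty)=0$.
\end{lemma}

\begin{proof}
The function $k_y:=e^{-|\cdot-y|/2}$ satisfies $(f,k_y)=f(y)$. It is normalized, and $(K_uk_y,k_y)=u(y)$. For a finite sum $u=\sum p_i\varphi(\cdot-y_i)$ we have $K_u=\sum p_i(\cdot,k_{y_i})k_{y_i}$, so
\[
\|K_u\|_{HS}^2=\sum_{i,j}p_ip_je^{-|y_i-y_j|}=\tfrac12E(u).
\]
Such sums are dense in $H^1$, so the identity extends to all $u$.

Let $h:=f'+f/2$. Since $\langle u,\phi\rangle=\int A(\phi+\phi')dx$, the equation $K_uf=cf$ says that
\[
\int_\R(h-\lambda Af)\Big(\phi'+\frac\phi2\Big)dx=\lambda\int_\R Ah\phi\,dx\qquad\text{for all }\phi\in H^1 .
\]
This is (\ref{sys}). We have $g\in L^2$ and $g'\in L^1+L^2$, so $g(\pm\infty)=0$. The system (\ref{sys}) has zero trace, so the determinant of two solutions is constant. For two eigenfunctions it vanishes at infinity, which proves simplicity.
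\end{proof}

The next lemma shows that the Lax pair of \cite{CH} remains valid through wave breaking.

\begin{lemma}\label{lem-lax}
Let $c\ne0$ be an eigenvalue of $K_{u_0}$, and let $(f_0,g_0)$ solve (\ref{sys}) with $f_0$ normalized. For each $s$, let $Y=(\tilde f,\tilde g)^\top$ solve
\begin{equation}\label{M}
\dot Y=\mathcal MY,\quad Y(0,s)=\begin{pmatrix}f_0(s)\\g_0(s)\end{pmatrix},\qquad
\mathcal M:=\begin{pmatrix}\frac12(c-V)&-c\\[2pt] \frac\lambda2I_+&\frac12(V-c)\end{pmatrix}.
\end{equation}
At every regular time, the functions defined by $(f,g)(t,X(t,s))=(\tilde f,\tilde g)(t,s)$ solve (\ref{sys}), and $f(t,\cdot)$ is a normalized eigenfunction of $K_{u(t,\cdot)}$ with eigenvalue $c$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_+$ and $I=I_+$. In the variable $s$, the system (\ref{sys}) is $Y_s=\mathcal LY$ with
\[
\mathcal L:=\begin{pmatrix}\lambda w\psi-\frac12w^2&w^2\\[2pt]-\lambda^2\psi^2&\frac12w^2-\lambda w\psi\end{pmatrix}.
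\]
Let $d:=\frac\lambda2(\psi^2-Iw^2)$. From (\ref{psi}), (\ref{sder}), and $2c\lambda=1$ we compute
\[
\dot{\mathcal L}-\mathcal M_s=\begin{pmatrix}d&w\psi-Vw^2\\ d-\lambda^2(V\psi^2-Iw\psi)&-d\end{pmatrix}=\mathcal{ML}-\mathcal{LM}.
\]
The matrix $\mathcal M$ is bounded and continuous, and $|\mathcal M_s|\le Ce^{Ct}(1+u_0'^2)$ by (\ref{wp}). Hence $Y$ is locally absolutely continuous in $s$, and the integral form of (\ref{M}) can be differentiated in $s$. The difference $Y_s-\mathcal LY$ then solves the linear equation in (\ref{M}) with zero initial value, so it vanishes.

Since $|Y(t,s)|\le e^{Ct}|Y(0,s)|$, the function $Y(t,\cdot)$ is bounded, and $\int|Y|^2w^2ds<\infty$ by (\ref{wp}). At a regular time we thus have $f,g\in L^2\cap L^\infty$, and then $f\in H^1$ by (\ref{sys}). Finally, $\tilde h:=w\tilde g+\lambda\psi\tilde f$ satisfies $\partial_t\tilde h=\frac c2(\lambda\psi\tilde f-w\tilde g)$. Therefore
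\[
\partial_t(\tilde h^2)=c(\lambda^2\psi^2\tilde f^2-w^2\tilde g^2)=-c\,\partial_s(\tilde f\tilde g).
\]
Thus $\int\tilde h^2ds$ is constant in time. At regular times it equals $\int h^2dx=(f,f)$.
\end{proof}

The main step is to show that each eigenfunction travels with speed equal to its eigenvalue.

\begin{lemma}\label{lem-loc}
In the setting of Lemma \ref{lem-lax}, for every $\eta>0$,
\[
\int_{|x-ct|>\eta t}\Big(f_x^2+\frac14f^2\Big)dx\to0\qquad\text{as }t\to\infty\text{ through regular times}.
\]
\end{lemma}

\begin{proof}
The reflected solution has the simple eigenvalue $-c$, with eigenfunction $f(t,-x)$. It therefore suffices to treat the region $x>(c+\eta)t$, for both signs of $c$. Constants $C$ depend only on $E_0$ and $c$.

We begin with two estimates at a fixed regular time. The matrix of (\ref{sys}) is a constant matrix with eigenvalues $\pm\frac12$ plus a term of size $O(|A|+A^2)$, and $\|A\|_{L^2}^2=E_0$. Gronwall's inequality gives
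\begin{equation}\label{transfer}
|(f,g)(x)|\le C|(f,g)(y)|\exp\Big(\frac12|x-y|+C\sqrt{|x-y|}\Big).
\end{equation}
Next, suppose that $\kappa:=|\lambda|\,\|A\|_{L^2(x,\infty)}\le\frac14$. By (\ref{sys}), $g(y)=\lambda\int_y^\infty e^{(y-y')/2}Ah\,dy'$. With all norms taken on $(x,\infty)$, this formula and the equation for $f$ give
\[
\max(\|g\|_{L^2},\|g\|_{L^\infty})\le\kappa\|h\|_{L^2},\qquad \|f\|_{L^\infty}\le|f(x)|+\|h\|_{L^2}.
\]
Since $h=g+\lambda Af$, it follows that $\|h\|_{L^2}\le2\kappa|f(x)|$. Hence
\begin{equation}\label{cone}
|g(x)|\le2\kappa^2|f(x)|,\qquad \int_x^\infty\Big(f_x^2+\frac14f^2\Big)dy=\|h\|_{L^2}^2+\frac12f(x)^2\le f(x)^2 .
\end{equation}
At $t=0$ we have $\kappa\to0$ as $x\to\infty$, and $(e^{x/2}f_0)'=e^{x/2}(g_0+\lambda Af_0)$. By (\ref{cone}) and Gronwall's inequality,
\begin{equation}\label{decay}
e^{x/2}|f_0(x)|\le e^{o(x)}\qquad\text{as }x\to\infty .
\end{equation}

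Now fix a large $L\ge2(\sqrt{E_0}+|c|+\eta)$. Let $\tau$ be a large regular time, and follow the characteristic with label $s=L\tau$. For $0\le t\le\tau$ we have $s/2\le X(t,s)\le2s$. Choose a smooth function $0\le\chi\le1$ with $\chi=0$ on $(-\infty,s/4]$, $\chi=1$ on $[s/2,\infty)$, and $|\chi'|\le8/s$. By (\ref{local}) and the identities $\int I_+w^2ds'=\int\psi_+^2ds'=E_0$,
\[
\frac d{dt}\int_\R\chi(X)\psi_+^2\,ds'=\int_\R\chi'(X)V(\psi_+^2+I_+w^2)\,ds'\le\frac Cs .
\]
For large $\tau$ it follows that $J_+(t,s)\le J_+(0,s/4)+C/L\le2C/L$ on $[0,\tau]$. For large $L$, (\ref{cone}) then applies at $x=X(t,s)$ and gives $|\tilde g|\le(C/L)|\tilde f|$ for a.e.\ $t\le\tau$, including $t=\tau$. By (\ref{M}),
\[
\partial_t(e^{X/2}\tilde f)=e^{X/2}\Big(\frac c2\tilde f-c\tilde g\Big).
\]
Let $x_*:=X(\tau,s)$. Using (\ref{decay}), we obtain
\[
|(f,g)(\tau,x_*)|\le\exp\Big(-\frac12(x_*-c\tau)+\frac{C\tau}L+o(\tau)\Big),
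\]
where $o(\tau)$ refers to $\tau\to\infty$ with $L$ fixed. By (\ref{transfer}), the same bound holds with $x_*$ replaced by any $x\in[(c+\eta)\tau,x_*]$. If $L$ is chosen so that $C/L\le\eta/8$, then $|(f,g)|\le e^{-\eta\tau/4}$ on this interval for large $\tau$. By (\ref{sys}), the interval contributes at most $C(1+L\tau)e^{-\eta\tau/2}$ to the integral in the lemma. By (\ref{cone}), the half-line $(x_*,\infty)$ contributes at most $e^{-\eta\tau/2}$.
\end{proof}

The shape of the eigenfunctions will be identified by the following inequality.

\begin{lemma}\label{lem-ineq}
If $f$ is normalized and $\mu:=\max f^2=f(\zeta)^2$, then $\mu\le1$ and
\[
\|f^2\|_{H^1}^2\le2-2(1-\mu)^2,\qquad \|f^2-\varphi(\cdot-\zeta)\|_{H^1}^2\le2(1-\mu^2).
\]
\end{lemma}

\begin{proof}
Let $\Phi(x):=\int_{-\infty}^x(f'^2+\frac14f^2)dy$. Since $|(f^2)'|\le2\Phi'$, we have $f^2\le2\min(\Phi,1-\Phi)\le1$. Therefore
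\[
\|f^2\|_{H^1}^2=4\int_\R f^2\Phi'dx\le4\int_0^1\min(2y,2-2y,\mu)\,dy=4\mu-2\mu^2 .
\]
The last bound follows from $\langle f^2,\varphi(\cdot-\zeta)\rangle=2\mu$ and $\|\varphi\|_{H^1}^2=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-res}]
By Lemma \ref{lem-spec}, the eigenvalues $c_j$ are simple and $2\sum c_j^2=E_0$. We first let $t\to\infty$ through regular times. Let $f_j$ be the normalized eigenfunctions from Lemma \ref{lem-lax}, and let $f_j^2$ attain its maximum $\mu_j(t)$ at $x_j(t)$. By the definition of $K_u$, we have $\langle u,f_j^2\rangle=2c_j$.

The $H^1$ density of $f_j^2$ is $4f_j^2(f_j'^2+\frac14f_j^2)$, and $f_j^2\le1$. By Lemma \ref{lem-loc}, the $H^1$ norm of $f_j^2$ on $\{|x-c_jt|>\eta t\}$ tends to zero for every $\eta>0$. In particular, $\langle f_j^2,f_k^2\rangle\to0$ for $j\ne k$. Expanding the square and using Lemma \ref{lem-ineq}, we find
\[
0\le\Big\|u-\sum_{j\le n}c_jf_j^2\Big\|_{H^1}^2\le2\sum_{j>n}c_j^2-2\sum_{j\le n}c_j^2(1-\mu_j)^2+o(1).
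\]
Since $n$ is arbitrary, $\mu_j\to1$ for each $j$. Hence $x_j(t)/t\to c_j$, and $f_j^2-\varphi(\cdot-x_j)\to0$ in $H^1$ by Lemma \ref{lem-ineq}. It follows that
\begin{equation}\label{height}
u(t,x_j(t))=\tfrac12\langle u,\varphi(\cdot-x_j)\rangle\to c_j .
\end{equation}

If $t>0$ is not regular, set $x_j(t):=x_j(t')$ for some regular $t'\in(t,t+1/t)$. The derivatives $\dot X$ and $\dot V$ are bounded, and $u(t,\cdot)$ is bounded in $H^1$. Hence $\|u(t,\cdot)-u(t',\cdot)\|_{L^\infty}\le C|t-t'|^{1/2}$. Thus (\ref{height}) and $x_j(t)/t\to c_j$ hold as $t\to\infty$ without restriction. Consequently,
\[
\Big\|u-\sum_{j\le n}c_j\varphi(\cdot-x_j)\Big\|_{H^1}^2=E(u(t,\cdot))-2\sum_{j\le n}c_j^2+o(1).
\]
The left side is nonnegative for every $n$, and $E(u(t,\cdot))\le E_0$. Therefore $E(u(t,\cdot))\to E_0$, and (\ref{res}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-late}]
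By Lemma \ref{lem-spec}, $c\ge\max u_0>0$. Every other peakon in (\ref{res}) tends to zero in $H^1(\beta t,\infty)$. Since $n$ is arbitrary, (\ref{asymp}) follows. The assertion about data near $\varphi$ follows from
\[
\|u_0-\varphi\|_{H^1}^2=E_0-4u_0(0)+2\ge2(c-1)^2+2\sum_{c_j\ne c}c_j^2 .
\]

Suppose that (\ref{late}) fails. Then there are $\theta\in(0,1)$ and, for all large $t$, a point $\zeta(t)$ such that, for a.e.\ $x>\beta t$,
\begin{equation}\label{sides}
|A|\le\theta c\ \text{ if }x>\zeta(t),\qquad |B|\le\theta c\ \text{ if }x<\zeta(t).
\end{equation}
By (\ref{asymp}), the following limits hold in the norm of $L^2(\beta t,\infty)$:
\begin{equation}\label{ABlim}
A-2c\varphi(\cdot-x_c)\mathbf 1_{x<x_c}\to0,\qquad B-2c\varphi(\cdot-x_c)\mathbf 1_{x>x_c}\to0 .
\end{equation}
Comparing (\ref{sides}) with (\ref{ABlim}) on short intervals adjacent to $x_c$ shows that $\zeta-x_c\to0$. We may therefore replace $x_c$ by $\zeta$ in (\ref{asymp}) and (\ref{ABlim}).

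Choose $\ell>0$ with $2e^{-\ell}-\theta>1$, and put $\kappa:=c^2(1-e^{-2\ell})$. Let $t$ be large and regular. If $\zeta-\ell\le X<\zeta$, then $A=2u-B\ge c$ for a.e.\ such label. If $X<\zeta-\ell$, then $J_+\ge\kappa$ by (\ref{ABlim}). If $X>\zeta$, then $J_+=o(1)$ uniformly. Hence there are a regular time $t_1$ and a continuous function $\omega$, with $\omega<\kappa$ and $\omega(\infty)=0$, such that for every regular $t\ge t_1$ and a.e.\ $s$ one of the following holds:
\[
{\rm(a)}\quad |\psi_+|\le\theta c|w|\ \text{ and }\ J_+\le\omega(t);\qquad\quad
{\rm(b)}\quad |\psi_+|\ge c|w|\ \text{ or }\ J_+\ge\kappa .
\]
Alternative (a) holds where $X>\zeta$. By Fubini's theorem, we can fix a label $s$ for which (a) holds at $t_1$ and one of the alternatives holds for a.e.\ $t\ge t_1$. The two alternatives define closed sets of times, and these are disjoint because $(w,\psi_+)\ne(0,0)$ by (\ref{wp}). Their union is closed and has full measure, so it is all of $[t_1,\infty)$. By connectedness, (a) holds for all $t\ge t_1$. In particular, $J_+(t,s)\to0$.

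Along regular times, (\ref{ABlim}) now gives $\liminf(X(t,s)-\zeta)\ge0$. By (\ref{asymp}) and (\ref{ABlim}), on this characteristic,
\[
V=c\varphi(X-\zeta)+o(1),\qquad I_+=o(1),\qquad I_-=\int_{-\infty}^Xe^{x-X}B^2dx=4V(c-V)+o(1).
\]
Thus $\dot V=V(c-V)+o(1)$ by (\ref{J}), and this extends to all times by continuity. Since $\dot X=V$ and $\liminf X/t\ge c$, we have $V>c/2$ at arbitrarily late times. The equation for $\dot V$ then keeps $V>c/2$ for all large $t$. By (\ref{J}), $J_+(\cdot,s)$ is eventually nondecreasing. As it tends to zero, it vanishes for large $t$. The inequality $|\dot J_+|\le CJ_+$ then gives $J_+(0,s)=0$. So $u_0+u_0'=0$ on $(s,\infty)$, and $m_0$ vanishes there. This contradicts the assumption on the support of $m_0$.
\end{proof}

\section{Conclusion}

A small Lipschitz perturbation of a peakon stays small in $W^{1,\infty}$ exactly when the perturbed momentum is ordered and vanishes ahead of the peak. Every other perturbation either grows to an orbital distance close to one or breaks. In $H^1$, by contrast, every solution resolves into peakons, whether or not it breaks.

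Two quantitative questions remain. Theorem \ref{th-law} determines the breaking time only in directions with $\rho_->0$, and our proof of Theorem \ref{th-break} gives no upper bound on $T$ for the other breaking data. Theorem \ref{th-res} gives no rate of convergence and locates the peakons only up to $o(t)$. It would also be interesting to know whether the three cases of Theorem \ref{th-main} persist for the Degasperis--Procesi equation, where the identities of Lemma \ref{lem-id} would need a substitute.

\end{document}
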